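\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\newtheorem{Rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\tr}{\mathrm{tr}\,}

\title{Commuting differential operators and the fundamental group: a quantum Taimanov theorem without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the Laplacian of a smooth Riemannian metric on a closed $n$-manifold is one of $n$ algebraically independent, commuting, self-adjoint differential operators. We prove that the fundamental group is virtually abelian of rank at most $n$. Neither analyticity nor any condition on the singularities of the system is needed. We also show that the product of the orders of the operators bounds the dimension of every irreducible unitary representation of the fundamental group, which is an obstruction even when this group is finite. The results apply to geodesically equivalent metrics and to separation of variables.
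\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n$ with a smooth positive density, and $E\to M$ is a Hermitian vector bundle of rank $\ell\ge1$. The main case is $E=M\times\C$. ``Smooth'' means $C^\infty$.

\begin{Def}\label{def}{\rm
A \emph{quantum integrable system} on $M$ is a collection of differential operators $P_1,\dots,P_n$ with smooth coefficients, acting on sections of $E$, such that
\begin{enumerate}
\item[(i)] the $P_i$ are formally self-adjoint and commute pairwise;
\item[(ii)] $P_1$ has order two, and its principal symbol is $g^{ij}p_ip_j\cdot\Id$ for a Riemannian metric $g$;
\item[(iii)] $R(P_1,\dots,P_n)\ne0$ for every nonzero polynomial $R$ with constant coefficients.
\end{enumerate}
If $P_i$ has order at most $d_i\ge1$, we call $D=\ell\, d_1\cdots d_n$ the \emph{degree} of the system.}
\end{Def}

In the scalar case, the principal symbols of the $P_i$ are commuting integrals of the geodesic flow of $g$, polynomial in momenta. Condition (iii) holds as soon as these integrals are functionally independent at one point, as one sees from the part of $R$ of highest weighted degree. Lower order terms are arbitrary, so potentials and magnetic fields are allowed.

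We determine how large the fundamental group of such a manifold can be. Known restrictions on the topology of an integrable system in dimension $n\ge 3$ come from controlling the set where the integrals are dependent, by analyticity, by a tameness or nondegeneracy assumption, or by explicit normal forms. Our argument never looks at this set. It compares two facts about the universal cover.

\begin{itemize}
\item For all joint eigenvalues outside one algebraic hypersurface, the space of joint eigenfunctions has dimension at most $D$. This follows from a count of Taylor coefficients at a single point.
\item Some of these finite-dimensional spaces occur in the spectral decomposition of $L^2$. The deck group acts on $L^2$ with matrix coefficients tending to zero, and this is possible only if the group is almost commutative.
\end{itemize}

\subsection{The fundamental group}

\begin{Th}\label{main}
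Let $M$ carry a quantum integrable system of degree $D$, and let $\Gamma=\pi_1(M)$. Then:
\begin{enumerate}
\item[\rm(a)] $\Gamma$ contains a subgroup of finite index isomorphic to $\Z^r$, with $r\le n$;
\item[\rm(b)] every irreducible unitary representation of $\Gamma$ has dimension at most $D$;
\item[\rm(c)] $\Gamma$ contains an abelian subgroup of index at most $(D!)^2$.
\end{enumerate}
\end{Th}

\begin{Ex}
The flat torus shows that $r=n$ occurs. On the flat Klein bottle take the Laplacian and $-i\partial_x$, where $x$ runs along the axis of the glide reflection. Here $D=2$, and the fundamental group has irreducible representations of dimension two. Thus equality can hold in (b).
\end{Ex}

\begin{Ex}
One cannot replace $n$ operators by $n-1$. If $\Sigma$ is a surface of genus at least two, the Laplacian of $\Sigma\times T^{n-2}$ commutes with the $n-2$ translations of the torus. Likewise, on a compact quotient of the Heisenberg group, the Laplacian of a left-invariant metric commutes with the central vector field. By Theorem \ref{main}, no choice of metric on these manifolds yields one more operator.
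\end{Ex}

\subsection{Joint eigenfunctions on the universal cover}

Let $X$ be the universal cover of $M$. We use the same letters for the lifts of $E$ and $P_i$, and write $P=(P_1,\dots,P_n)$. For $b\in\C^n$ put
$$
\Sol(b)=\{u\in C^\infty(X,E):\ P_iu=b_iu,\quad i=1,\dots,n\}.
$$
No growth condition is imposed on $u$.

\begin{Th}\label{finite}
For every quantum integrable system of degree $D$ there is a nonzero polynomial $R\in\C[t_1,\dots,t_n]$ such that
$$
\dim\Sol(b)\le D\qquad\mbox{whenever}\quad R(b)\ne0 .
$$
\end{Th}

\begin{Rem}
We do not assume that the principal symbols have no common complex zero. It matters that the exceptional set lies in \emph{one} hypersurface. A countable union of hypersurfaces could contain the whole joint spectrum.
\end{Rem}

\begin{Rem}
Several ingredients have classical sources. The dimension count behind Theorem \ref{finite} goes back to Burchnall and Chaundy \cite{BC}. For algebraic coefficients, the joint eigenvalue problem of an integrable system is studied as a holonomic system in \cite{BEG}. Lemma \ref{mult} uses the method of generalised eigenfunction expansions \cite{Be}. Lemma \ref{fc} is a version of the theorem of Kaniuth \cite{Ka} and Smith \cite{Sm} on the type I part of a regular representation. The passage from (b) to (c) is due to Isaacs and Passman \cite{IP}. What is new, to our knowledge, is the use of these tools to restrict the topology of an integrable system.
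\end{Rem}

\section{History, motivation and applications}

Two problems lie behind this paper. The first is discussed by Bolsinov and Matveev in \cite[\S2.3]{BM}, and the second is posed by Bolsinov and Jovanovi\'c in \cite[\S3.1]{BJ}.

\medskip\noindent
{\bf Topological geodesic rigidity problem.} \emph{Decide which manifolds carry two non-proportional metrics with the same unparametrised geodesics.}

\medskip\noindent
{\bf Multidimensional Kolokol'tsov problem.} \emph{Find topological obstructions to the integrability of geodesic flows by integrals that are polynomial in momenta and have smooth coefficients.}

\medskip
They are linked because geodesically equivalent metrics produce commuting quadratic integrals. Theorem \ref{main} answers the second problem for integrals that are symbols of commuting self-adjoint operators, and the integrals arising in the first problem are of this kind.

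\subsection{Motivation I. Topological obstructions to integrability}

Kozlov \cite{Koz} excluded analytically integrable geodesic flows on surfaces of genus at least two. Kolokol'tsov \cite{Kol} excluded polynomial integrals on these surfaces without assuming analyticity, by an argument with holomorphic differentials that is specific to dimension two.

In higher dimensions, Taimanov \cite{Ta} proved that analytic integrability forces the fundamental group to be virtually abelian. His proof needs the singular set of the system to be tame. The conclusion fails for general smooth integrals, on nilmanifolds by Butler \cite{Bu} and on Sol-manifolds by Bolsinov and Taimanov \cite{BT}. Paternain \cite{Pa} obtained obstructions from topological entropy under nondegeneracy assumptions. Very recently, Chen and Jiang \cite{CJ} and Liu, Liu and Zhang \cite{LLZ} proved that analytically integrable geodesic flows have zero entropy. These two results again assume analyticity.

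Theorem \ref{main}(a) reaches Taimanov's conclusion about $\pi_1$ for smooth coefficients. It excludes groups that entropy cannot exclude, such as the Heisenberg group. Parts (b) and (c) restrict finite groups, about which Taimanov's theorem says nothing.

\begin{Cor}\label{top}
Let $M$ carry a quantum integrable system.
\begin{enumerate}
\item If $M$ is aspherical, it is homotopy equivalent to a closed flat manifold.
\item If $n=3$, then $M$ is finitely covered by $S^3$, $S^2\times S^1$ or $T^3$. Each of these three manifolds carries such a system.
\end{enumerate}
Moreover, for every $n\ge4$ and every $D$ there is a closed $n$-manifold with finite fundamental group that carries no system of degree at most $D$.
\end{Cor}

\begin{proof}
In case 1 the group $\Gamma$ is torsion-free and virtually $\Z^n$, hence is the fundamental group of a closed flat manifold. Case 2 follows from the description of closed 3-manifolds with virtually abelian fundamental group given by geometrisation \cite{AFW}. For the examples take the standard Laplacian together with, respectively, two commuting rotations, a rotation and a translation, or two translations. Finally, every finite group is the fundamental group of a closed $n$-manifold when $n\ge4$. Apply (b) to a group with an irreducible character of degree greater than $D$.
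\end{proof}

\subsection{Motivation II. Geodesically equivalent metrics}

For geodesically equivalent metrics $g,\bar g$, put
$$
L=\left|\frac{\det\bar g}{\det g}\right|^{\frac1{n+1}}\bar g^{-1}g .
$$
The splitting construction of \cite{BM} restricts the topology when the characteristic polynomial of $L$ has an admissible global factorisation. Where eigenvalues collide, such a factorisation may not exist, and in the Riemannian case the collisions were analysed directly \cite{Ma,KM}. The metrics are in general not analytic, and the singular set of the integrals can be wild \cite{KM}. If $L$ has simple spectrum at one point, Theorem \ref{main} makes this analysis unnecessary for questions about $\pi_1$.

\begin{Cor}\label{geo}
Let $g,\bar g$ be geodesically equivalent Riemannian metrics on $M$, and suppose that $L$ has $n$ distinct eigenvalues at some point. Then the conclusions of Theorem \ref{main} hold with $D=2^n$.
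\end{Cor}

\begin{proof}
Matveev and Topalov \cite{MT} proved that the formally self-adjoint operators
$$
-\mathrm{div}\circ\mathrm{adj}(t\,\Id-L)\circ\mathrm{grad},\qquad t\in\R,
$$
commute pairwise. Take their $n$ coefficients as polynomials in $t$. The leading one is the Laplacian. At the given point, in an orthonormal eigenbasis of $L$, their symbols span the same space as $p_1^2,\dots,p_n^2$. Hence (iii) holds.
\end{proof}

That $\pi_1(M)$ is virtually abelian in this situation is a theorem of Matveev, see \cite[\S1]{KM}. Theorem \ref{main} shows that it is a general property of commuting operators, and adds bounds that depend only on $n$.

\subsection{Motivation III. Separation of variables}

Let $K_1=g,K_2,\dots,K_n$ be Killing tensors of a Riemannian metric on $M$. Assume that near each point of an open dense set they are the St\"ackel tensors of an orthogonal separable coordinate system. Assume also that the Ricci tensor is diagonal in these coordinates. This is the Robertson condition, under which the variables separate in the Helmholtz equation. Nothing is assumed about the remaining points, where the coordinates degenerate. For comparison, Kiyohara's global theory of separable metrics \cite{Ki} assumes that the degenerations are ``proper''.

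\begin{Cor}\label{sep}
In this situation the conclusions of Theorem \ref{main} hold with $D=2^n$.
\end{Cor}

\begin{proof}
Under the Robertson condition the operators $-\mathrm{div}\circ K_i\circ\mathrm{grad}$ commute in separable coordinates \cite{BCR}. By continuity they commute on $M$. Their symbols are independent because the St\"ackel matrix is invertible.
\end{proof}

Our results fall short of the two problems above in the following respects. A family of commuting polynomial integrals need not come from commuting operators, since the natural quantisation has curvature obstructions \cite{Ca}. We do not prove Taimanov's conclusion for smooth systems that cannot be quantised. We also obtain no obstruction from fewer than $n$ operators, and condition (ii) confines us to Riemannian signature.

\section{Proofs}

We use Aronszajn's unique continuation theorem \cite{Ar} in the following form. Let $P_1$ be as in (ii), and let $u$ solve $P_1u=b_1u$ on a connected manifold, with $b_1\in\C$. If $u$ vanishes to infinite order at one point, then $u\equiv0$.

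\subsection{A dimension count and proof of Theorem \ref{finite}}

Fix $x_0\in X$, local coordinates $x^1,\dots,x^n$ centred at $x_0$, and a local frame of $E$. Let $\cO=\C[[x^1,\dots,x^n]]$ and let $\K$ be its field of fractions. The derivations $\partial_j$ extend to $\K$.

The only elements of $\K$ killed by all $\partial_j$ are the complex numbers. Indeed, let $f/h$ be such an element, in lowest terms. Then $h$ divides every $\partial_jh$. Comparing orders of vanishing shows that $h$ is a unit. So $f/h$ is a power series with zero derivatives.

Replace the coefficients of the $P_i$ by their Taylor series at $x_0$. This gives commuting operators on $\cO^\ell$. Let $\varepsilon^1,\dots,\varepsilon^\ell$ be the maps that take the components of a vector, and let $\cM$ be the $\K$-vector space of finite sums
$$
Q=\sum_{\beta,\nu}q_{\beta\nu}\,\partial^\beta\circ\varepsilon^\nu,\qquad q_{\beta\nu}\in\K .
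$$
Each $Q$ maps $\cO^\ell$ to $\K$. The subspace $\cM_m$ of operators of order at most $m$ has dimension $\ell\binom{m+n}{n}$ over $\K$.

The maps $Q\mapsto Q\circ P_i$ are $\K$-linear, commute with each other, and send $\cM_m$ to $\cM_{m+d_i}$. They make $\cM$ a module over the polynomial ring $\K[t]=\K[t_1,\dots,t_n]$:
$$
\Bigl(\sum_\alpha a_\alpha t^\alpha\Bigr)\cdot Q=\sum_\alpha a_\alpha\,Q\circ P^\alpha,\qquad P^\alpha=P_1^{\alpha_1}\cdots P_n^{\alpha_n}.
$$
If $u\in\cO^\ell$ satisfies $P_iu=b_iu$ for all $i$, then
\begin{equation}\label{eval}
(a\cdot Q)\,u=a(b)\,Qu\qquad\mbox{for all }a\in\K[t],\ Q\in\cM,
\end{equation}
where $a(b)\in\K$ is the value of $a$ at $t=b$.

\begin{Lemma}\label{count}
Any $D+1$ elements of $\cM$ are linearly dependent over $\K[t]$.
\end{Lemma}

\begin{proof}
Let $Q_0,\dots,Q_D\in\cM_s$. Consider all the elements $Q_k\circ P^\alpha$ with $\sum_i d_i\alpha_i\le m$. They lie in $\cM_{m+s}$. As $m\to\infty$, their number and the dimension of $\cM_{m+s}$ are, respectively,
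$$
\frac{D+1}{d_1\cdots d_n}\cdot\frac{m^n}{n!}+O(m^{n-1})\qquad\mbox{and}\qquad \ell\cdot\frac{m^n}{n!}+O(m^{n-1}).
$$
Since $D+1>\ell\,d_1\cdots d_n$, they are linearly dependent over $\K$ for large $m$. Such a dependence is a nontrivial $\K[t]$-linear relation among the $Q_k$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{finite}.}
Choose a maximal $\K[t]$-independent family $Q_1,\dots,Q_q$ in $\cM$. By Lemma \ref{count}, $q\le D$. By maximality, every element of $\cM$ has a multiple, by a nonzero element of $\K[t]$, in the submodule generated by the $Q_k$.

Apply this to the finitely many elements $\varepsilon^\nu$ and $\partial_j\circ Q_k$. Multiplying the resulting factors and clearing denominators, we find a nonzero $a\in\cO[t]$ with
\begin{equation}\label{rel}
a\cdot\varepsilon^\nu=\sum_{m}c^\nu_m\cdot Q_m,\qquad
a\cdot(\partial_j\circ Q_k)=\sum_m c_{jkm}\cdot Q_m,
\end{equation}
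where $c^\nu_m,\,c_{jkm}\in\K[t]$. Expand $a=\sum_\beta R_\beta(t)\,x^\beta$ with $R_\beta\in\C[t]$, and let $R$ be any nonzero coefficient $R_\beta$.

Suppose $R(b)\ne0$. Then $a(b)\ne0$ in $\K$. For a formal solution $u\in\cO^\ell$ of $P_iu=b_iu$, $i=1,\dots,n$, put $w=(Q_1u,\dots,Q_qu)\in\K^q$. By \eqref{eval} and \eqref{rel}, the vector $w$ determines $u$, and
\begin{equation}\label{pfaff}
\partial_jw=A_jw,\qquad (A_j)_{km}=c_{jkm}(b)/a(b),\qquad j=1,\dots,n .
\end{equation}

Let $w_1,\dots,w_s$ be a maximal $\K$-independent family of solutions of \eqref{pfaff}, so that $s\le q$. Every solution has the form $w=\sum f_kw_k$ with $f_k\in\K$. Differentiating gives $\sum(\partial_jf_k)w_k=0$, so $f_k\in\C$. Thus the formal solutions $u$ form a complex vector space of dimension at most $D$. By unique continuation, an element of $\Sol(b)$ is determined by its Taylor series at $x_0$. Hence $\dim\Sol(b)\le D$. \qed

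\subsection{Spectral decomposition on the universal cover}

From now on $R$ is the polynomial of Theorem \ref{finite}. The group $\Gamma$ acts unitarily on $L^2=L^2(X,E)$ and commutes with the $P_i$.

We recall the standard elliptic theory on a cover of a closed manifold \cite{At,Sh}. Define the Sobolev spaces $H^s$ by means of a lifted metric and connection, and let $H^\infty=\bigcap_sH^s$.
\begin{itemize}
\item Compactly supported smooth sections are dense in each $H^s$, and $P_i:H^{s+d_i}\to H^s$ is bounded.
\item $P_1$ is essentially self-adjoint and bounded below. For large $c$, the operator $(P_1+c)^N:H^{2N}\to L^2$ is an isomorphism for every $N\ge1$.
\item For $s>n/2$ we have $\sup|u|\le C\|u\|_{H^s}$.
\end{itemize}

\begin{Lemma}\label{space}
There is a nonzero closed $\Gamma$-invariant subspace $\cH\subset L^2$, contained in $H^\infty$, with the following properties.
\begin{enumerate}
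\item The $P_i$ restrict to commuting bounded self-adjoint operators on $\cH$.
\item $R(P)$ is injective on $\cH$.
\item $\sup|u|\le C\|u\|_{L^2}$ for all $u\in\cH$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cH_\Lambda$ be the spectral subspace of $P_1$ for $(-\infty,\Lambda]$. It is $\Gamma$-invariant and lies in $H^\infty$. All Sobolev norms on it are equivalent to the $L^2$ norm, which gives property 3.

The operator $G=(P_1+c)^{-1}$ is a bijection of $H^\infty$ and commutes there with each $P_i$. For $2N\ge d_i$, the operator $B_i=P_iG^N$ is bounded on $L^2$. It commutes with $G$ on the dense subspace $H^\infty$, hence everywhere, and therefore preserves $\cH_\Lambda$. So $P_i=B_i(P_1+c)^N$ preserves $\cH_\Lambda$ and is bounded on it. The $P_i$ are symmetric and commute on $H^\infty$, which gives property 1 on $\cH_\Lambda$.

The union of the spaces $\cH_\Lambda$ is dense in every $H^{2N}$. By (iii), $R(P)$ is a nonzero differential operator, so it is nonzero on some $\cH_\Lambda$. Let $\cH$ be the orthogonal complement of $\ker R(P)$ in this $\cH_\Lambda$. The kernel is invariant under the unitary action of $\Gamma$ and under the self-adjoint operators $P_i$. So is $\cH$.
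\end{proof}

By the spectral theorem in direct integral form \cite{Di},
\begin{equation}\label{direct}
\cH=\int^\oplus_{\R^n}\cH_b\,d\mu(b),
\end{equation}
where $\mu$ is a finite, nonzero, compactly supported measure, $\cH_b\ne0$ almost everywhere, and $P_i$ acts as multiplication by $b_i$. Since $R(P)$ is injective, $R(b)\ne0$ for almost every $b$.

\begin{Lemma}\label{mult}
$\dim\cH_b\le D$ for almost every $b$.
\end{Lemma}

\begin{proof}
Suppose not. Then there are a Borel set $S$ with $\mu(S)>0$ and measurable fields $e_0(b),\dots,e_D(b)\in\cH_b$, orthonormal for $b\in S$. Define isometries
$$
J_k:L^2(S,\mu)\to\cH,\qquad J_kf=fe_k .
$$

Let $U\subset X$ be open and relatively compact. By property 3 of Lemma \ref{space}, any orthonormal family $(u_j)$ in $\cH$ satisfies $\sum_j|u_j(x)|^2\le\ell C^2$ at every point. Hence restriction $\cH\to L^2(U,E)$ is a Hilbert--Schmidt operator. Its composition with $J_k$ therefore has a square-integrable kernel on $S\times U$.

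These kernels agree as $U$ increases. We obtain measurable families $\psi_k(b)\in L^2_{\rm loc}(X,E)$ such that
\begin{equation}\label{kernel}
\langle J_kf,\varphi\rangle=\int_Sf(b)\,\langle\psi_k(b),\varphi\rangle\,d\mu(b)
\end{equation}
for all $f\in L^2(S,\mu)$ and $\varphi\in C^\infty_c(X,E)$.

We have $\langle J_kf,P_i\varphi\rangle=\langle J_k(b_if),\varphi\rangle$. Since $f$ is arbitrary, \eqref{kernel} gives
$$
\langle\psi_k(b),P_i\varphi\rangle=b_i\langle\psi_k(b),\varphi\rangle\quad\mbox{for almost every }b\in S.
$$
Let $\varphi$ run through a countable dense set of test sections. We conclude that, for almost every $b\in S$, the equations $P_i\psi_k(b)=b_i\psi_k(b)$ hold in the sense of distributions. As $P_1$ is elliptic, $\psi_k(b)$ is smooth. Thus $\psi_k(b)\in\Sol(b)$.

By Theorem \ref{finite}, the sections $\psi_0(b),\dots,\psi_D(b)$ are linearly dependent for almost every $b\in S$. Their Gram matrix in $L^2(U,E)$, for one fixed nonempty $U$, is thus a measurable family of singular matrices. Choose measurably a unit vector $(f_0(b),\dots,f_D(b))$ with $\sum_kf_k(b)\psi_k(b)=0$ on $U$. By unique continuation this sum vanishes on all of $X$.

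Put $v=\sum_kJ_kf_k$. By \eqref{kernel}, $v$ is orthogonal to every test section, so $v=0$. But the $e_k(b)$ are orthonormal, so $\|v\|^2=\mu(S)>0$. This is a contradiction.
\end{proof}

\subsection{Vanishing of characters}

Let $\Phi\subset\Gamma$ be the subgroup of elements whose conjugacy class is finite.

\begin{Lemma}\label{fc}
The index of $\Phi$ in $\Gamma$ is at most $D^2$. Consequently $\Gamma$ contains a subgroup of finite index isomorphic to $\Z^r$ for some $r$.
\end{Lemma}

\begin{proof}
Each $\gamma\in\Gamma$ commutes on $\cH$ with the $P_i$, hence with multiplication by every bounded measurable function of $b$. It is therefore decomposable with respect to \eqref{direct}, see \cite{Di}. Since $\Gamma$ is countable, we obtain unitary representations $\pi_b$ of $\Gamma$ on $\cH_b$ for almost every $b$.

By Lemma \ref{mult}, there is a set $S$ of positive measure on which $\dim\cH_b$ is a constant $d$ with $1\le d\le D$. Choose a measurable orthonormal basis $e_1(b),\dots,e_d(b)$ over $S$, extended by zero, and put $\chi_b(\gamma)=\tr\pi_b(\gamma)$. For a bounded measurable function $f$ on $S$,
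\begin{equation}\label{char}
\int_Sf(b)\,\chi_b(\gamma)\,d\mu(b)=\sum_{k=1}^d\langle\gamma(fe_k),e_k\rangle_{L^2}.
\end{equation}

For any $u,v\in L^2$, the number $\langle\gamma u,v\rangle$ tends to zero as $\gamma$ leaves every finite subset of $\Gamma$. This is clear for compactly supported $u,v$, because the action on $X$ is properly discontinuous, and it follows in general by density. So the right-hand side of \eqref{char} tends to zero. The left-hand side is constant on conjugacy classes. It must therefore vanish on every infinite conjugacy class. Since $f$ is arbitrary and $\Gamma$ is countable, there is $b\in S$ with
$$
\chi_b(\gamma)=0\quad\mbox{for all }\gamma\notin\Phi .
$$

If $\gamma_1,\dots,\gamma_N$ lie in distinct cosets of $\Phi$, then
$$
\tr\bigl(\pi_b(\gamma_i)^*\pi_b(\gamma_j)\bigr)=\chi_b(\gamma_i^{-1}\gamma_j)=0\qquad(i\ne j).
$$
The $\pi_b(\gamma_i)$ are thus pairwise orthogonal nonzero elements of the $d^2$-dimensional space $\mathrm{End}\,\cH_b$. Hence $N\le D^2$.

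Being of finite index in a finitely generated group, $\Phi$ is finitely generated. The centraliser of each of its generators has finite index, so the centre of $\Phi$ has finite index in $\Gamma$. This centre is a finitely generated abelian group, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We begin with an observation about a closed manifold. Let a finite cover of $M$ be given, and twist the operators by a flat Hermitian bundle on it. The eigenspaces of $P_1$ are finite-dimensional and invariant under the $P_i$, so there is an orthonormal basis of smooth joint eigensections. The operator $R(P)$ is diagonal in this basis. It is nonzero, since locally it is the original operator tensored with the identity. Hence
\begin{equation}\label{generic}
\mbox{there is a joint eigenvalue } b\in\R^n \mbox{ with } R(b)\ne0 .
\end{equation}

\medskip\noindent{\bf Part (a).}
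In view of Lemma \ref{fc}, it remains to prove that $r\le n$. Let $M'=X/\Z^r$, a finite cover of $M$. Choose a smooth map $h:X\to\R^r$ with $h(\gamma x)=h(x)+\gamma$ for $\gamma\in\Z^r$. For $\theta\in\R^r$ the operators
$$
P_j(\theta)=e^{-i\langle\theta,h\rangle}\circ P_j\circ e^{i\langle\theta,h\rangle}
$$
descend to $M'$. They commute, are formally self-adjoint, and have coefficients polynomial in $\theta$.

Let $b^0$ be a joint eigenvalue at $\theta=0$ with $R(b^0)\ne0$, as in \eqref{generic}. Let $V(\theta)$ be the spectral subspace of $P_1(\theta)$ for a small interval around $b^0_1$. For $\theta$ in a small ball $B$ about $0$, the spaces $V(\theta)$ form a smooth family of finite-dimensional spaces of smooth sections. The $P_j(\theta)$ act on them as smooth families of commuting Hermitian matrices. Shrinking $B$, we may assume that $R(P(\theta))\ne0$ on $V(\theta)$ for all $\theta\in B$, and that distinct points of $B$ give distinct characters $\gamma\mapsto e^{i\langle\theta,\gamma\rangle}$ of $\Z^r$.

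Choose $\theta_1\in B$ at which the number of distinct joint eigenvalues on $V(\theta)$ is maximal. Near $\theta_1$ these eigenvalues cannot split, so they are smooth functions of $\theta$. One of them is a smooth map
$$
b:B_1\to\R^n,\qquad R(b(\theta))\ne0,
$$
defined on a smaller ball $B_1$ about $\theta_1$.

If $v_\theta$ is a corresponding eigensection, then $e^{i\langle\theta,h\rangle}v_\theta$ belongs to $\Sol(b(\theta))$ and transforms under $\Z^r$ by the character defined by $\theta$. Nonzero sections that transform by distinct characters are linearly independent. By Theorem \ref{finite}, every fibre of $b$ therefore has at most $D$ points. If $r>n$, the constant rank theorem, applied where the rank of $b$ is maximal, would give a fibre of positive dimension. Hence $r\le n$.

\medskip\noindent{\bf Part (b).}
Irreducible unitary representations of a virtually abelian group are finite-dimensional. Let $\rho:\Gamma\to U(W)$ be one. Apply \eqref{generic} to the flat bundle over $M$ defined by $\rho$. We obtain $b$ with $R(b)\ne0$ and a nonzero $\Gamma$-equivariant section $u$ of $E\otimes W$ over $X$ with $P_iu=b_iu$.

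Contraction with $u$ is a nonzero $\Gamma$-equivariant linear map $W^*\to\Sol(b)$. It is injective because $W^*$ is irreducible. By Theorem \ref{finite}, $\dim W\le D$.

\medskip\noindent{\bf Part (c).}
We use the following result \cite{IP}, \cite[Theorem 12.23]{Is}: a finite group whose irreducible characters all have degree at most $D$ has an abelian subgroup of index at most $(D!)^2$.

By (a), there is a decreasing sequence of normal subgroups $N_k\subset\Gamma$ of finite index with trivial intersection. By (b), the quoted result applies to each $\Gamma/N_k$. So there are subgroups $A_k\subset\Gamma$ of index at most $(D!)^2$ with $[A_k,A_k]\subset N_k$. A finitely generated group has only finitely many subgroups of a given index, so one subgroup $A$ occurs for infinitely many $k$. Its commutator subgroup lies in $\bigcap_kN_k$ and is trivial. This completes the proof of Theorem \ref{main}. \qed

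\end{document}
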